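\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}

\title{Simple Lebesgue spectrum for smooth area preserving flows on surfaces.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a $C^\infty$ area preserving flow on the two-torus, with a single fixed point, which has simple Lebesgue spectrum. It is a suspension flow over a rotation, under a roof function with one singularity. This solves Banach's problem for smooth flows, in the lowest possible dimension. More generally, every closed surface which admits a transitive flow carries smooth area preserving flows with Lebesgue spectrum of any prescribed finite multiplicity. The method also gives a rank one probability preserving transformation with Lebesgue spectrum.
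\end{abstract}

\section{Introduction.}
\subsection{Motivation and main references.}
Consider an area preserving flow on a surface with finitely many fixed points. On each minimal component it is a suspension flow over a rotation or an interval exchange transformation, and the roof function blows up at the orbits which fall into fixed points. Such flows have zero entropy, but the singularities stretch the Birkhoff sums of the roof, and this can make them mixing. Kochergin \cite{Ko} proved mixing for degenerate saddles. For the asymmetric logarithmic singularities found by Arnold \cite{Ar}, mixing was proved by Sinai and Khanin \cite{SK} over typical rotations, and by Ulcigrai \cite{Ul} and Ravotti \cite{Ra} over typical interval exchanges.

Mixing is a spectral property, and behind these theorems lies the question of which spectra a surface flow can have. The spectrum is singular for smooth flows on the torus without fixed points or closed orbits \cite{Ka1}, and for typical minimal flows with simple saddles \cite{FKU}. In the opposite direction, Fayad, Forni and Kanigowski \cite{FFK} proved that typical flows on the torus with a sufficiently degenerate fixed point have Lebesgue spectrum of \emph{infinite} multiplicity.

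As recalled in \cite{FFK}, the spectrum of mixing surface flows was often discussed in connection with Banach's problem, which asks for a system with \emph{simple} Lebesgue spectrum. Two results on this problem are closest to ours. Prikhod'ko \cite{Pr} gave a measure-theoretic construction of rank one flows with simple Lebesgue spectrum. A recent preprint of OpenAI \cite{OA1} constructs a volume preserving $C^\infty$ diffeomorphism of $\T^3$ with simple Lebesgue spectrum. The problems for maps and for flows are different, since the time-one map of a flow with Lebesgue spectrum always has infinite multiplicity. To our knowledge, no smooth flow with Lebesgue spectrum of finite multiplicity was known on any manifold.

Here we show that such flows exist already on surfaces.

\subsection{Definitions and Main Results.}
We write $\T=\R/\Z$, $e(x)=\exp(2\pi i x)$ and $\hat\psi(\lambda)=\int\psi(t)e(\lambda t)\ud t$. The Lebesgue measure of a set $E$ is $|E|$. Norms without a subscript are $L^2$ norms.

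\paragraph{Suspension flows.}
Let $\alpha\in\R$ and let $f$ be an integrable function on $\T$ with $\inf f>0$. Its Birkhoff sums are $S^\alpha_kf(x)=\sum_{0\le j<k}f(x+j\alpha)$. For an integer $m\geq1$ put
\[
X_m=\{(x,y)\,|\ x\in\R/m\Z,\ 0\le y<f(x)\}.
\]
The flow $\varphi_t$ on $X_m$ increases $y$ at unit speed, with $(x,f(x))$ identified with $(x+\alpha,0)$. It preserves area, and is ergodic if $\alpha$ is irrational. For $m=1$ this is the usual suspension flow, and $X_m$ is an $m$-fold cover of it.

\paragraph{Lebesgue spectrum.}
A flow preserving a finite measure has \emph{Lebesgue spectrum of multiplicity $m$} if the group $U_tF=F\circ\varphi_{-t}$, acting on $L^2$ functions of zero mean, is unitarily equivalent to $m$ copies of the group of translations of $L^2(\R)$. For $m=1$ the spectrum is called \emph{simple}. Such a flow is mixing, by the Riemann--Lebesgue lemma.

\paragraph{Main Results.}
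\begin{thm}\label{torus}
There is a $C^\infty$ flow on $\T^2$ which preserves Lebesgue measure, has exactly one fixed point, and has simple Lebesgue spectrum.
\end{thm}

\begin{thm}\label{surfaces}
Let $M$ be a closed connected surface with a smooth positive area density, other than the sphere, the projective plane and the Klein bottle. For every integer $m\ge1$ there is a $C^\infty$ area preserving flow on $M$ with Lebesgue spectrum of multiplicity $m$.
\end{thm}

A fixed point is necessary in Theorem \ref{torus}, by \cite{Ka1}. The three surfaces excluded in Theorem \ref{surfaces} carry no transitive flow, by the Poincar\'e--Bendixson theorem and \cite{Ma}. Our flows are not typical: the rotation number is Liouville, the vector field is flat at its zeros, and on surfaces other than the torus the zeros include a graph. We prove nothing about analytic flows or non-degenerate saddles.

The main combinatorial step also answers the question of whether a rank one transformation can have Lebesgue spectrum (see \cite{Bo}).

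\begin{thm}\label{rankone}
There is a rank one transformation of a probability space with simple Lebesgue spectrum.
\end{thm}

\subsection{A criterion for simple Lebesgue spectrum.}
\paragraph{Towers.}
Let $U_t$ be a strongly continuous unitary group on a separable Hilbert space $\cH$. A \emph{tower of height $H$} is a linear isometry $J:L^2(0,H)\to\cH$ such that $U_tJ\psi=J(\psi(\cdot-t))$ whenever $\psi$ and $\psi(\cdot-t)$ both vanish outside $(0,H)$. The following is a variant of the Riesz product description of rank one systems \cite{Bo}.

\begin{lemma}[Spectral criterion]\label{criterion}
Let $J_n$ be towers of heights $H_n$ and let $\sum\eta_n<\infty$. For each $n$ let $\nu_n=\sum_kc_k\delta_{t_k}$ be a finite sum of point masses such that $\sum|c_k|^2\le1$ and the intervals $(t_k,t_k+H_n)$ are disjoint and contained in $(n,H_{n+1}-n)$. Assume that for all $F\in\cH$ and $\psi\in C_c^\infty(0,H_n)$:
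\begin{enumerate}
\item[(i)] $\dist\big(F,J_nL^2(1,H_n-1)\big)\to0$;
\item[(ii)] $\|J_{n+1}(\nu_n*\psi)-J_n\psi\|\le\eta_n(\|\psi\|+\|\psi'\|)$;
\item[(iii)] $\|(|\hat\nu_n|-1)\hat\psi\|_{L^2[1/n,n]}\le\eta_n\|\psi\|$.
\end{enumerate}
Then $U_t$ has simple spectrum, and on $(0,\infty)$ its maximal spectral type is Lebesgue.
\end{lemma}

\begin{proof}
Write $U(\xi)=\int\xi(t)U_t\ud t$. If $\psi\in L^2(1,H_n-1)$ and $\xi\in C_c^\infty(0,1)$, then
\begin{equation}\label{conv}
U(\psi)J_n\xi=U(\xi)J_n\psi=J_n(\xi*\psi).
\end{equation}
Letting $\xi$ run through an approximate identity and using (i), we see that any two vectors are arbitrarily close to a common cyclic subspace. If the spectrum were not simple, there would be two unit vectors with the same spectral measure and orthogonal cyclic spaces. A cyclic subspace has fibres of dimension at most one in the spectral decomposition, so the squared norms of their projections to it would add up to at most $1$. Hence the spectrum is simple.

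Given $\psi\in C_c^\infty(0,H_n)$, put $\psi_n=\psi$ and $\psi_{k+1}=\nu_k*\psi_k$. The norms of $\psi_k$ and $\psi_k'$ do not increase. By (ii), $J_k\psi_k$ converges to a vector $F_{n,\psi}$, and
\begin{equation}\label{limitvector}
\|F_{n,\psi}-J_n\psi\|\le(\|\psi\|+\|\psi'\|)\sum_{k\ge n}\eta_k .
\end{equation}
For fixed $t$ and large $k$ we have $\langle U_tJ_k\psi_k,J_k\psi_k\rangle=\int e(\lambda t)|\hat\psi_k|^2\ud\lambda$. So $|\hat\psi_k|^2\ud\lambda$ converges weakly to the spectral measure of $F_{n,\psi}$. By (iii), $|\hat\psi_k|$ converges in $L^2_{loc}(0,\infty)$ to a function $D$, and
\begin{equation}\label{limitdensity}
\big\|D-|\hat\psi|\big\|_{L^2[1/n,n]}\le\|\psi\|\sum_{k\ge n}\eta_k .
\end{equation}
Thus the spectral measure of $F_{n,\psi}$ has density $D^2$ on $(0,\infty)$.

By (i) and (\ref{conv}), every vector $U(\xi)F$ is a limit of vectors $J_n\psi^{(n)}$, with $\psi^{(n)}\in C^\infty_c(0,H_n)$ bounded in $L^2$ together with its derivative. By (\ref{limitvector}) the vectors $F_{n,\psi}$ are therefore dense, and all spectral measures are absolutely continuous on $(0,\infty)$.

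Finally, let $E\subset(0,\infty)$ be compact with $|E|>0$, and fix a non-zero $\psi\in C_c^\infty(0,1)$. Since $\hat\psi\ne0$ almost everywhere, (\ref{limitdensity}) shows that the spectral measure of $F_{n,\psi}$ charges $E$ when $n$ is large.
\end{proof}

\paragraph{Intuitive explanation of the mechanism.}
Stretching of Birkhoff sums tilts horizontal segments. This produces mixing, but it also destroys the towers which would make the spectrum simple. A roof which is a step function produces no tilt. However, a smooth flow can imitate only a number of steps which is very small compared with the height of the current tower, while (iii) requires a very large number of steps.

We resolve this conflict by alternating two operations. First, orbits drift slowly across the current tower, while the return time grows exactly exponentially. This needs no steps, makes the tower as tall as we wish, and creates only a bounded tilt. For suitable drift speeds, the twisted Birkhoff sums have modulus close to $1$ along most orbits. Second, we cut the tall tower into columns so thin that the tilt is negligible on each of them, and stack them with suitable delays. The delays give separate frequencies to different groups of columns, so that the unknown phases of the twisted sums cannot interfere. The number of columns is fixed before the height is chosen, and this is what makes the flow smooth.

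\paragraph{Outline of the proof and sources of the ideas.}
The delays are constructed in Section \ref{delaysec}, which ends with the proof of Theorem \ref{rankone}. To pass from a torus to $\Z$ we spread Fourier coefficients by quadratic phases, sample along chirps, and pack arcs by a hypergraph matching. This scheme is, as we recall it, that of the 2026 preprints of OpenAI on flat polynomials with coefficients $\pm1$ \cite{OA2}. We quote no statement from them, and prove in full the version for many characters which we need. We combine it with Dillon's partial spread functions \cite{Di}, which are flat at all frequencies $\lambda$ at once.

Section \ref{expsec} treats exponential stretching. The exponential phase and the recurrence argument are due to Prikhod'ko \cite{Pr}; we need a pointwise version and prove it. In Section \ref{roofsec} we build the roof by successive rational approximations, in the spirit of \cite{AK,Fa}, and verify the criterion. Section \ref{smoothsec} realizes the flow smoothly; the passage to other surfaces follows an idea of Katok \cite{Ka2}.

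\section{Flat sequences of delays.}\label{delaysec}
When $R$ divides $N$, put $j(i)=\lfloor iR/N\rfloor$. This divides $\{0,\dots,N-1\}$ into $R$ equal groups.

\begin{prop}[Flat delays]\label{delays}
Let $R\ge1$, $A\ge1$ and $\delta>0$. There is an integer $p$ such that, for arbitrarily large multiples $N$ of $R$, one can find integers $s_0,\dots,s_{N-1}\in[0,p]$, a measurable partition $E_0,\dots,E_{R-1}$ of $\T$ with $|E_j|\le2/R$, and a function $\cE$ on $\T$ with $\|\cE\|\le\delta$, with the following property. If $\dist(\lambda,\Z)\ge1/A$ and $V_0,\dots,V_{R-1}$ are complex numbers of modulus at most $2$, then
\begin{equation}\label{flat}
\bigg|\,\Big|\frac1{\sqrt N}\sum_{i=0}^{N-1}V_{j(i)}\,e(\lambda s_i+iz)\Big|-|V_j|\,\bigg|\le\cE(z),\qquad z\in E_j .
\end{equation}
\end{prop}

It is essential that $\cE$ depends neither on $\lambda$ nor on the $V_j$.

\subsection{Chirps.}
\begin{lemma}\label{chirp}
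(a) As $|\mu|\to\infty$, the function $e(\mu z^2/2)$ on $[-\frac12,\frac12)$ is within $o(1)$ in $L^2$ of a trigonometric polynomial with frequencies $|k|<|\mu|/2$, whose coefficients all have modulus $|\mu|^{-1/2}$.

(b) Fix $0<|\sigma|\le\frac12$. As $M\to\infty$ through odd integers,
\[
\sqrt{\frac{|\sigma|}M}\,\Big|\sum_{|k|<M/2}e\Big(\frac{\sigma k^2}{2M}+kz\Big)\Big|\longrightarrow 1_{[-|\sigma|/2,\,|\sigma|/2]}(z)\qquad\text{in }L^2(\T).
\]
\end{lemma}

\begin{proof}
Fix $\eta>0$. By the convergence of the Fresnel integral,
\[
\Big|\int_{-1/2}^{1/2}e(\mu u^2/2-\xi u)\ud u\Big|=(1+o(1))|\mu|^{-1/2}\quad\text{uniformly for }|\xi|\le(\tfrac12-\eta)|\mu| .
\]
In (b), for $|z|\le|\sigma|/2$ the derivative of the phase is monotone and at most $\frac12$ in modulus. So the sum differs by $O(1)$ from the corresponding integral, to which the formula applies with $\mu=\sigma M$. In both cases the values thus found account for a proportion $1-2\eta+o(1)$ of the squared norm given by Parseval's identity. Let $\eta\to0$.
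\end{proof}

\subsection{A model on a torus.}
Let $p$ be an odd prime, $G=(\Z/p\Z)^2$ and $K=p^2-1$. The letter $\chi$ runs over the $K$ non-trivial characters of $G$. Note that two primitive integer vectors are proportional only if they agree up to sign.

\begin{lemma}\label{model}
For each $\eta>0$ there exist a map $\Pi:\T^D\to G$ which is continuous almost everywhere, a vector $v\in\R^D$ with rationally independent coordinates, a finite set $S=-S$ of primitive vectors of $\Z^D$, a partition $S=\bigcup_\chi S_\chi$ and numbers $c_b$, such that
\[
\sum_{b\in S}|b\cdot v|=1,\qquad |c_b|^2=K|b\cdot v|,\qquad\Big\|\chi(\Pi(y))-\sum_{b\in S_\chi}c_b\,e(b\cdot y)\Big\|\le\eta .
\]
\end{lemma}

\begin{proof}
\emph{Primitive frequencies.} Define $\pi_0:\T^2\to G$ by $\pi_0(y)=\lfloor py\rfloor$, coordinatewise. If $\chi(x)=e(c\cdot x/p)$, the Fourier coefficients of $\chi\circ\pi_0$ are supported on $c+p\Z^2$. Their squared moduli form a probability distribution. If, say, $0<c_1<p$, its first coordinate takes each of the coprime values $c_1$ and $c_1-p$ with positive probability.

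Put $\pi(y_1,\dots,y_d)=\sum\pi_0(y_i)$. The distribution associated with $\chi\circ\pi$ is that of $d$ independent samples, so for large $d$ it is mostly carried by primitive vectors. Hence there is a finite set $\{\pm a_1,\dots,\pm a_n\}$ of primitive vectors, outside which each $\chi\circ\pi$ has Fourier mass at most $\eta^2$. We may assume that each $a$ in this set occurs in exactly one $\chi\circ\pi$, with coefficient $C_a\ne0$. By conjugation, $|C_{-a}|=|C_a|$.

\emph{Linear forms.} Choose $v_0\in\R^{2d}$ with all $a_j\cdot v_0\ne0$, and $u_1,\dots,u_n$ such that $a_j\cdot u_i=0$ if and only if $i=j$. Put $v_i=u_i+t\rho_iv_0$, where $\rho_i>0$. As $t\to0^+$,
\[
\prod_{i=0}^n|a_j\cdot v_i|=t\rho_j\,|a_j\cdot v_0|^2\prod_{1\le i\le n,\ i\ne j}|a_j\cdot u_i|\;(1+O(t)).
\]
Choose the $\rho_j$ so that the right hand side is $t|C_{a_j}|^2(1+O(t))$, and fix $t$ so small that the relative error is below $\eta$.

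\emph{Spreading.} For $z\in[-\frac12,\frac12)^n$, identified with $\T^n$, and for large $\mu$, let
\[
\Pi(y,z)=\pi\Big(y+\frac\mu2\sum_{i=1}^nz_i^2v_i\Big).
\]
This substitution preserves $L^2$ norms and turns $e(a\cdot y)$ into $e(a\cdot y)\prod_ie(\mu(a\cdot v_i)z_i^2/2)$. By Lemma \ref{chirp}(a), up to an error $o(1)$ the term $C_ae(a\cdot y)$ becomes a polynomial with frequencies $b=(a,k)$, $|k_i|<\mu|a\cdot v_i|/2$, whose coefficients have squared modulus
\[
\frac{|C_a|^2}{\mu^n\prod_{i\ge1}|a\cdot v_i|}=\frac{|a\cdot v_0|}{t\mu^n}\,(1+O(\eta)).
\]
Let $S$ be the set of all these $b$; they are primitive. The squared moduli add up to $K(1+O(\eta))$. Take $v$ close to a multiple of $(v_0,0)$, with rationally independent coordinates and $\sum_S|b\cdot v|=1$. The squared moduli are then $K|b\cdot v|(1+O(\eta))$. Rescaling the coefficients proves the lemma with $O(\eta)$ in place of $\eta$.
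\end{proof}

\subsection{Packing of arcs.}
We use the Frankl--R\"odl--Pippenger theorem, in the following form.

\begin{thm}[see Kahn \cite{Kahn}]\label{FRP}
For every $k\ge2$ and $\eta>0$ there is $\gamma>0$ with the following property. Give non-negative weights to the $k$-element subsets of a finite set, so that the subsets containing any given point have total weight at most $1$, and those containing any two given points have total weight at most $\gamma$. Then there is a family of disjoint subsets of positive weight whose number is at least $1-\eta$ times the sum of all the weights.
\end{thm}

\begin{lemma}\label{packing}
Let $S=\{\pm b_1,\dots,\pm b_k\}$ be a set of $2k\ge4$ primitive vectors of $\Z^D$, with weights $w_b=w_{-b}>0$ of sum $1$. For all $R$ and $\eta>0$ there are a multiple $Z$ of $R$ and points $\beta_0,\dots,\beta_{Z-1}\in\T^D$ such that the arcs of $\T$ with centres $b\cdot\beta_l$ and lengths $w_b/Z$ cover a set of measure at least $1-\eta$.
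\end{lemma}

\begin{proof}
\emph{Slots.} Choose even integers $n_i$, with sum $n$, such that $n_i/2n$ is within a factor $1\pm\eta$ of $w_{b_i}$. Tile $\R$ with period $n$ by intervals of lengths $n_1,\dots,n_k$ with integer endpoints, and let $c_i+n\Z$ be the centres of the intervals of type $i$. Fix a multiple $W\ge n/\eta$ of $n$, and let $Q$ be a prime tending to infinity.

Cut $\{1,\dots,(Q-1)/2\}$ into \emph{runs} of $W$ consecutive integers, discarding the remainder. Give the runs independent uniform shifts $\xi\in\Z/n\Z$. Let $C_i$ consist of the points $c$ of the runs with $c\equiv c_i+\xi\pmod n$, where $\xi$ is the shift of the run containing $c$. Each $C_i$ has the same cardinality $Z_0=Q/2n+O(1)$. The intervals of length $n_i$ centred at $\pm C_i$, $1\le i\le k$, cover a proportion $1-O(\eta)$ of $\R/Q\Z$.

\emph{Degrees.} Call $\beta\in(\Z/Q\Z)^D$ \emph{admissible} if $b_i\cdot\beta\in\pm C_i$ for all $i$. An admissible $\beta$ selects one point in each $C_i$. Let $\deg c$ be the number of admissible $\beta$ which select $c$, and put $\Delta=2Q^{D-1}n^{1-k}$.

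Consider $s$ non-zero linear forms on a vector space over $\Z/Q\Z$, pairwise distinct up to sign. Outside a proportion $O(1/Q)$ of the space, their values lie, up to sign, in $s$ different runs. The values then belong to prescribed sets $\pm C_i$ with probability $n^{-s}$. For large $Q$ the $b_i$ are pairwise linearly independent modulo $Q$. So this remark applies to the $k$ forms $b_j\cdot\beta$. It also applies, on each of the two spaces $\{(\beta,\beta')\,|\ b_i\cdot\beta=\pm b_i\cdot\beta'\}$, to the $2k-1$ forms $b_j\cdot\beta$ (all $j$) and $b_j\cdot\beta'$ ($j\neq i$). We obtain
\[
\mathbb E\sum_{c\in C_i}\deg c=(1+o(1))Z_0\Delta,\qquad\mathbb E\sum_{c\in C_i}(\deg c)^2=(1+o(1))Z_0\Delta^2 .
\]
We can therefore fix the shifts so that $\sum_i\sum_{c\in C_i}(\deg c-\Delta)^2=o(Z_0\Delta^2)$.

\emph{Matching.} There are now $(1+o(1))Z_0\Delta$ admissible vectors, and only $o(Z_0\Delta)$ of them select a point of degree above $(1+\eta)\Delta$. Let each of the others contribute the weight $1/((1+\eta)\Delta)$ to the set it selects. Two given points are selected by at most $4Q^{D-2}=o(\Delta)$ vectors. By Theorem \ref{FRP} there are $Z\ge(1-3\eta)Z_0$ admissible vectors which select disjoint sets, and we may assume that $R$ divides $Z$.

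Divide these vectors by $Q$ to get the $\beta_l$. The arcs of length $n_i/Q$ centred at $\pm b_i\cdot\beta_l$ cover measure $1-O(\eta)$. Since $w_{b_i}/Z=(1+O(\eta))\,n_i/Q$, the lemma follows with $O(\eta)$ in place of $\eta$.
\end{proof}

\subsection{Words with disjoint spectra.}
\begin{lemma}\label{words}
Let $R\ge1$ and $\eta>0$. For arbitrarily large multiples $N$ of $R$ there are $x_0,\dots,x_{N-1}\in G$ and a partition of $\T$ into measurable sets $E_{j,\chi}$, $0\le j<R$, such that
\[
\big\||P_{j,\chi}|-1_{E_{j,\chi}}\big\|\le\eta,\qquad\text{where}\quad P_{j,\chi}(z)=\frac1{\sqrt{KN}}\sum_{i:\ j(i)=j}\chi(x_i)e(iz).
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{model}, and then Lemma \ref{packing} with $w_b=|b\cdot v|$. Let $M$ be odd and large, and $N=ZM$. For $i=lM+\frac{M-1}2+k$, with $0\le l<Z$ and $|k|<M/2$, put
\[
y_i=k\beta_l+\frac{k^2}{2ZM}\,v\in\T^D,\qquad x_i=\Pi(y_i).
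\]
For every non-zero $b\in\Z^D$ we have $b\cdot v\neq0$, so the sum of $e(b\cdot y_i)$ over the $l$-th block is $O_b(\sqrt M)$ by van der Corput's second derivative test. Each block thus becomes equidistributed as $M\to\infty$.

Let $\widetilde P_{j,\chi}$ be obtained from $P_{j,\chi}$ by replacing $\chi(x_i)$ with $\sum_{S_\chi}c_be(b\cdot y_i)$. By equidistribution and Parseval's identity,
\[
\sum_{j,\chi}\|P_{j,\chi}-\widetilde P_{j,\chi}\|^2\le\eta^2+o(1).
\]
The polynomial $\widetilde P_{j,\chi}$ is a sum of terms indexed by the blocks $l$ of the $j$-th group and by $b\in S_\chi$. By Lemma \ref{chirp}(b) with $\sigma=b\cdot v/Z$, the modulus of the term $(l,b)$ converges in $L^2$ to the indicator of the arc with centre $-b\cdot\beta_l$ and length $w_b/Z$.

These arcs have total length $1$ and cover measure at least $1-\eta$. So the points covered exactly once have measure at least $1-2\eta$. Let $E_{j,\chi}$ consist of those whose arc comes from $\widetilde P_{j,\chi}$. Then
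\[
\sum_{j,\chi}\int_{E_{j,\chi}}(|P_{j,\chi}|-1)^2\le\eta^2+o(1),\qquad\text{hence}\qquad\sum_{j,\chi}\int_{E_{j,\chi}}|P_{j,\chi}|^2\ge1-4\eta-o(1).
\]
Since $\sum\|P_{j,\chi}\|^2=1$, the integrals over the complements add up to at most $4\eta+o(1)$. Adding the rest of $\T$ to one of the sets proves the lemma with $O(\sqrt\eta)$ in place of $\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{delays}]
Number the lines through the origin of $G$ by $0,\dots,p$. Let $s(x)$ be the number of the line containing $x\neq0$, and $s(0)=0$. Let $l_\chi$ be the number of the kernel of $\chi$. Put $\Sigma=\sum_{l=0}^pe(\lambda l)$, so that $|\Sigma|\le A$. The indicator of a line is the average of the $p$ characters which are trivial on it. Therefore
\[
e(\lambda s(x))=\frac\Sigma p+\frac1p\sum_\chi e(\lambda l_\chi)\chi(x)+(1-\Sigma)1_{\{0\}}(x)=a_0+\sum_\chi a_\chi\chi(x),
\]
where $a_0=O(A/p)$ and $\sqrt K|a_\chi|=1+O(A/p)$.

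Take the word of Lemma \ref{words} and put $s_i=s(x_i)$. Write $D_j(z)=N^{-1/2}\sum_{j(i)=j}e(iz)$. The normalized sum in (\ref{flat}) equals
\[
\sum_jV_j\Big(a_0D_j+\sum_\chi\sqrt K\,a_\chi P_{j,\chi}\Big).
\]
So, for $p\ge A$, (\ref{flat}) holds with $E_j=\bigcup_\chi E_{j,\chi}$ and
\[
\cE=\frac{CA}p\Big(1+\sum_j|D_j|\Big)+C\sum_{j,\chi}\big||P_{j,\chi}|-1_{E_{j,\chi}}\big|,
\]
where $C$ is absolute. We have $\|\cE\|\le2CA\sqrt R/p+CRK\eta$. Choose $p$ large and then $\eta$ small. Since $\|P_{j,\chi}\|^2=1/(KR)$, a small $\eta$ also gives $|E_j|\le2/R$.
\end{proof}

\subsection{A rank one transformation.}
\begin{proof}[Proof of Theorem \ref{rankone}]
Apply Proposition \ref{delays} with $R=1$, $A=n$ and $\delta=2^{-n}$, to get $p_n$, $N_n$, delays $s_i$ and a function $\cE_n$. Given a tower of height $H_n$, cut it into $N_n$ equal columns. Stack them with spacers into a tower of height $H_{n+1}=N_n(H_n+p_n)+2n$, the $i$-th column starting at level $t_i=n+i(H_n+p_n)+s_i$. The $p_n$ are known in advance and the $N_n$ can be arbitrarily large. So we can arrange that $H_n\ge2^n(p_n+2n)$, and the resulting rank one transformation has finite measure.

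Put $\nu_n=N_n^{-1/2}\sum\delta_{t_i}$. By (\ref{flat}), $\big||\hat\nu_n(\lambda)|-1\big|\le\cE_n((H_n+p_n)\lambda)$ when $\dist(\lambda,\Z)\ge1/n$. If $\psi$ is supported in $\{0,\dots,H_n-1\}$, then $|\hat\psi|^2$ has degree less than $H_n$, and so
\[
\int_\T|\hat\psi(\lambda)|^2\,\cE_n((H_n+p_n)\lambda)^2\ud\lambda=\|\psi\|^2\|\cE_n\|^2\le4^{-n}\|\psi\|^2 .
\]
Let $F$ be the function given by $\psi$ on the levels of the $n$-th tower, normalized so that $\|F\|=\|\psi\|$. As in Lemma \ref{criterion}, its spectral measure is the weak limit of $|\hat\psi\,\hat\nu_n\cdots\hat\nu_k|^2\ud\lambda$. The square roots of these densities converge in $L^2_{loc}(\T\setminus\{0\})$, and on $\{\dist(\lambda,\Z)\ge1/n\}$ the limit is within $2^{1-n}\|\psi\|$ of $|\hat\psi|$. Such functions $F$ are dense. Taking also $\psi=1_{\{0\}}$ and $n\to\infty$, we see that the maximal spectral type is Lebesgue on $\T\setminus\{0\}$. Rank one transformations are ergodic and have simple spectrum, which completes the proof.
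\end{proof}

\section{Exponential stretching.}\label{expsec}
Let $\mathbb L$ be the countable set of rational linear combinations of logarithms of positive rationals. Given $h,\varepsilon,r>0$, put
\begin{equation}\label{omega}
\omega(y)=\frac{hr}\varepsilon\exp\Big(\frac{\varepsilon y}r\Big),\qquad\vartheta(\lambda)=\frac{r-1}\varepsilon\,\big(1+\log(\lambda h)\big).
\end{equation}
We write $\{\cdot\}$ for the fractional part.

\begin{prop}[Twisted sums of modulus one]\label{stretch}
Let $w\in C_c^\infty(0,1)$ be non-negative, and let $A>1$, $\delta>0$, $m\ge1$. For every sufficiently large $L$ there is $\bar\varepsilon\in(0,1)$ with the following property. Assume $0<\varepsilon<\bar\varepsilon$, $\varepsilon\notin\mathbb L$ and $L\le\varepsilon h\le2L$. Then every progression $r_0+\mathbb N$ contains arbitrarily large $r$ for which the sums
\[
V(\lambda,v,\kappa)=\frac1{\sqrt r}\sum_{k\in\Z}w\Big(\frac{k+v}r\Big)\,e\big(\lambda\omega(k+v)+\kappa k\big)
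\]
satisfy, for all $\lambda\in[1/A,A]$, $v\in[0,1]$ and $\kappa\in\frac1m\Z$,
\begin{equation}\label{modulus}
\big||V(\lambda,v,\kappa)|-w(\{v+\vartheta(\lambda)\})\big|\le\delta .
\end{equation}
\end{prop}

\begin{proof}
\emph{The dual sum.} Fix $h$ and $\varepsilon$, and put $\Lambda=\lambda h$. By Poisson summation,
\[
V=\sum_{K\in\Z-\kappa}e(Kv)\,\sqrt r\int w(u)\,e\big(r(\Lambda\exp(\varepsilon u)/\varepsilon-Ku)\big)\ud u .
\]
Outside a fixed finite set of positive $K\in\frac1m\Z$ we have $|\Lambda\exp(\varepsilon u)-K|\ge c(1+|K|)$ on $[0,1]$. Two integrations by parts show that these terms contribute $o(1)$ as $r\to\infty$. For each remaining $K$ the phase has one critical point $u_K=\varepsilon^{-1}\log(K/\Lambda)$, with second derivative $\varepsilon K$. Stationary phase gives, uniformly in $\lambda$, $v$ and $\kappa$,
\begin{equation}\label{dual}
|V|=\bigg|\sum_{K}\frac{w(u_K)}{\sqrt{\varepsilon K}}\;e\Big(Kv+\frac{rK}\varepsilon\Big(1-\log\frac K\Lambda\Big)\Big)\bigg|+o(1).
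\end{equation}

\emph{Recurrence.} Since $\varepsilon\notin\mathbb L$, an integer combination of the numbers $\varepsilon^{-1}K\log K$ is an integer only if it is zero. By Kronecker's theorem there is a sequence $r\to\infty$ in $r_0+\mathbb N$ along which $(r-1)\varepsilon^{-1}K\log K\to0$ modulo $1$, for all $K$ in our finite set. Along this sequence, the phase in (\ref{dual}) may be replaced by
\[
K\xi+\frac K\varepsilon\Big(1-\log\frac K\Lambda\Big),\qquad\xi=v+\vartheta(\lambda).
\]

\emph{A Gauss sum.} Put $\mu=\varepsilon\Lambda\in[L/A,2AL]$ and $K=\Lambda+\ell$. Only $0\le\ell\le2\mu$ contribute, and for these
\[
\frac K\varepsilon\Big(1-\log\frac K\Lambda\Big)=\frac\Lambda\varepsilon-\frac{\ell^2}{2\mu}+O(\varepsilon\mu),\qquad u_K=\frac\ell\mu+O(\varepsilon),\qquad\varepsilon K=\mu(1+O(\varepsilon)).
\]
So, up to $O_{w,A,L}(\varepsilon)+o(1)$, $|V|$ is the modulus of $\mu^{-1/2}\sum_\ell w(\ell/\mu)\,e(\ell\xi-\ell^2/2\mu)$, where $\ell$ runs over a coset $\ell_0+\Z$. By Poisson summation again, this sum equals
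\[
\sum_{j\in\Z}e(j\ell_0)\,\sqrt\mu\int w(u)\,e\big(\mu((\xi-j)u-u^2/2)\big)\ud u .
\]
By stationary phase the $j$-th term has modulus $w(\xi-j)+O_w\big(\mu^{-1/2}(1+|\xi-j|)^{-2}\big)$. At most one $w(\xi-j)$ is non-zero, so the sum has modulus $w(\{\xi\})+O_w(\sqrt{A/L})$. Choose $L$ large, then $\bar\varepsilon$ small, then $r$ large.
\end{proof}

\section{Construction of the roof function.}\label{roofsec}
\subsection{Properties of the roof.}
Fix a smooth positive function $\rho_0$ on $\T\times[-\frac12,\frac12]$ minus the origin, equal to $1$ near the boundary and to $|z|^{-2}(\log|z|)^{-2}$ near the origin, where $z=(x,y)$. The function $f_0(x)=\int\rho_0(x,y)\ud y$ is smooth on $\T\setminus\{0\}$ and bounded away from zero. Differentiating under the integral, we find that as $x\to0$
\begin{equation}\label{f0}
f_0(x)=O\Big(\frac1{|x|\log^2|x|}\Big),\qquad|x|^{k+1}f_0^{(k)}(x)\to0\quad(k\ge0).
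\end{equation}
For a function $g$ supported in $[0,\frac15]$, put $[g]_k=\max_{j\le k}\sup_{x>0}x^{j+1}|g^{(j)}(x)|$.

\begin{prop}\label{roof}
Fix $m\ge1$. There are positive numbers $\gamma_n\to0$ with the following property. For any sequence $a_n\in(0,\frac15)$ there are an irrational $\alpha$ and an integrable function $g\ge0$, supported in $[0,\frac15]$ and smooth on $\T\setminus\{0\}$, such that:
\begin{enumerate}
\item $[g]_k<\infty$ for all $k$;
\item $\int_0^{a_n}g\ge\gamma_n/3$ for all $n$;
\item the flow on $X_m$ defined by $\alpha$ and $f=f_0+g$ has Lebesgue spectrum of multiplicity $m$.
\end{enumerate}
\end{prop}

The rest of this section proves Proposition \ref{roof}.

\paragraph{Parameters.}
The following are fixed for all $n\geq1$ before the construction starts. Put $\delta_n=4^{-n}/100$ and $A_n=n+1$. Take smooth functions $w_n,\zeta_n$ with values in $[0,1]$. The function $w_n$ is supported in $[3\delta_n,1-3\delta_n]$ and equals $1$ on $[4\delta_n,1-4\delta_n]$. The function $\zeta_n$ is supported in $[\delta_n/2,1-\delta_n/2]$ and equals $1$ on $[\delta_n,1-\delta_n]$.

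Apply Proposition \ref{stretch} to $w_n,A_n,\delta_n$, to get $L_n\ge2A_n/\delta_n$ and $\bar\varepsilon_n$. Choose an integer $R_n\ge10L_n/\delta_n$. Apply Proposition \ref{delays} to $R_n$, $2A_n^2$ and $\delta_n$, and divide the delays by $2A_n$. This gives $N_n\ge R_n$ and real delays $s_i$ for which (\ref{flat}) holds whenever $\lambda\in[1/A_n,A_n]$. Finally choose $\gamma_n>0$ with
\begin{equation}\label{gamma}
\gamma_n(N_n+1)^n\|\zeta_{n+1}\|_{C^n}<2^{-n}.
\end{equation}

\paragraph{Stages.}
The $n$-th \emph{stage} consists of an irreducible fraction $\alpha_n=p_n/q_n$, a roof $f_n$ and numbers $h_n>3$, $\varepsilon_n>0$. With $B_n=[\delta_n/q_n,(1-\delta_n)/q_n]$, we require:
\begin{enumerate}
\item[(S1)] $f_n-f_0\in C_c^\infty(0,\frac15)$ is non-negative, and is at least $1$ on $B_n$;
\item[(S2)] $S^{\alpha_n}_{q_n}f_n(x)=h_n\exp(\varepsilon_nq_nx)$ for $x\in B_n$;
\item[(S3)] $L_n\le\varepsilon_nh_n\le2L_n$, $\ \varepsilon_n<\bar\varepsilon_n$ and $\varepsilon_n\notin\mathbb L$.
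\end{enumerate}
The $n$-th tower will have base $B_n$ and height $H_n=h_n-2$. To start, take $\alpha_1=1/5$, a large $h_1$ and $\varepsilon_1$ as in (S3). Obtain $f_1$ by adding $\zeta_1(5x)\big(h_1\exp(5\varepsilon_1x)-S_5^{\alpha_1}f_0(x)\big)$ to $f_0$ on $(0,\frac15)$.

\subsection{The inductive step.}\label{stepsec}
In this subsection we drop the index $n$, and a prime stands for the index $n+1$.

\paragraph{The rotation number.}
Take integers with $\tilde pq-p\tilde q=1$ and $\tilde q$ large, and put
\[
p'=(N+1)\tilde p-p,\qquad q'=(N+1)\tilde q-q,\qquad\theta=\frac{N+1}{q'},\qquad r=\frac1{q\theta}=\frac{\tilde q}q-\frac1{N+1}.
\]
Then $p'\tilde q-\tilde pq'=1$, and $\alpha'=p'/q'$ satisfies
\begin{equation}\label{rotation}
q\alpha'=p+\theta,\qquad\tilde q\alpha'=\tilde p+\frac1{q'} .
\end{equation}
As $\tilde q$ varies, $r$ runs through a progression of difference $1$. We let $r\to\infty$ through values for which (\ref{modulus}) holds. All limits below refer to this, with the $n$-th stage and the parameters fixed. Birkhoff sums are taken over $\alpha'$.

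Let $x=u/q'$ with $0<u<1$, and put $v_i=(u+i)/(N+1)$. By (\ref{rotation}),
\begin{equation}\label{orbit}
x+(i\tilde q+kq)\alpha'=(k+v_i)\theta+i\tilde p+kp .
\end{equation}
During one period, the orbit of $x$ visits $(0,\theta)$ exactly at the times $i\tilde q$, $0\le i\le N$. After each visit it sweeps across $(0,1/q)$ in about $r$ steps of $q$ iterates each.

\paragraph{First correction: the time within a sweep.}
Let $\omega$ be given by (\ref{omega}). By (S2), both $\omega(x/\theta+1)-\omega(x/\theta)$ and $S_qf(x)$ converge to $h\exp(\varepsilon qx)$ in $C^\infty(B)$. Multiply their difference by a fixed smooth cutoff, supported in $B$ and equal to $1$ for $qx\in[2\delta,1-2\delta]$. This gives a function $g_1$ which tends to zero in $C^\infty$. For large $r$ an orbit starting in $B$ does not return to $B$ before time $q$. So $f^*=f+g_1$ satisfies
\begin{equation}\label{exact}
S_qf^*(x)=\omega(x/\theta+1)-\omega(x/\theta)\qquad\text{for }qx\in[2\delta,1-2\delta].
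\end{equation}
By (S1), $f^*\ge f_0$ for large $r$.

\begin{lemma}\label{sums}
Uniformly for $u\in I=[\delta'/2,1-\delta'/2]$, $j\in\Z$ and $0\le l\le q'$, and for each $k\ge1$,
\[
\frac1{\tilde q}S_{\tilde q}f^*\Big(\frac{u+j}{q'}\Big)\to\int f,\qquad\frac1{q'}S_{q'}f^*\Big(\frac u{q'}\Big)\to\int f,\qquad\frac{\mathrm d^k}{\mathrm du^k}S_lf^*\Big(\frac u{q'}\Big)=o(\tilde q).
\]
\end{lemma}

\begin{proof}
In the first two sums the points are within $1/q'$ of an equally spaced grid, and at distance at least $\delta'/2q'$ from $0$. Also $q'/\tilde q\to N+1$. By (\ref{f0}), $f$ has a monotone integrable majorant on each side of $0$, so these Riemann sums converge. The third expression is bounded by
\[
q'\sum_{|j|\le q'/2}\frac{|x_j|^{k+1}\,|(f^*)^{(k)}(x_j)|}{|u+j|^{k+1}},\qquad x_j=\frac{u+j}{q'} .
\]
By (\ref{f0}) the numerators are bounded, and tend to zero for each fixed $j$. Apply dominated convergence.
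\end{proof}

\paragraph{Second correction: the time between sweeps.}
Put $k_*=\lfloor r/2\rfloor$ and $\tilde h=\tilde q(\gamma+\int f)$. We prescribe the Birkhoff sums at the times $l_i=i\tilde q+k_*q$, $0\le i<N$, and $l_N=q'$. The targets are
\[
\tau_i(u)=t_*+i\tilde h+s_i+\omega(k_*+v_i)-hv_i\quad(i<N),\qquad\tau_N(u)=h'\exp(\varepsilon'u).
\]
Let $d_i(u)=\tau_i(u)-S_{l_i}f^*(u/q')$ and $d_{-1}=0$. The constants $t_*$ and $h'$ are defined by
\[
d_0(\tfrac12)=\gamma\tilde q,\qquad h'=S_{q'}f^*(1/2q')+d_{N-1}(\tfrac12)+\gamma\tilde q ,
\]
and $\varepsilon'\notin\mathbb L$ is chosen with $L'\le\varepsilon'h'\le2L'$. We claim that
\begin{equation}\label{slack}
(d_i-d_{i-1})/\tilde q\to\gamma\quad\text{in }C^\infty(I),\qquad0\le i\le N .
\end{equation}
At $u=\frac12$ this holds for $i=0$ by definition. For $0<i<N$ it follows from Lemma \ref{sums}, because $l_i-l_{i-1}=\tilde q$ and $\tau_i-\tau_{i-1}=\tilde h+O(1)$. In particular $d_{N-1}(\frac12)>0$, so for large $r$
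\begin{equation}\label{area}
h'/q'\ge(1-\delta)\int f .
\end{equation}
Hence $\varepsilon'\to0$ and $\tau_N=h'+O(1)$, which gives the case $i=N$. Finally, every derivative of the $\tau_i$ is bounded independently of $r$, and those of the Birkhoff sums are $o(\tilde q)$. This proves (\ref{slack}).

Define $g_2$, supported in $(0,\theta)$, by
\[
g_2\Big(\frac{u+i}{q'}\Big)=\zeta_{n+1}(u)\,\big(d_i(u)-d_{i-1}(u)\big),\qquad0<u<1,\quad0\le i\le N,
\]
and let $f_{n+1}=f+g_1+g_2$. By telescoping, $S_{l_i}f_{n+1}(u/q')=\tau_i(u)$ when $u/q'\in B'$. So (S1)--(S3) hold at stage $n+1$ for large $r$. By (\ref{slack}) and (\ref{gamma}) we may also assume that
\begin{equation}\label{small}
[g_1]_n+[g_2]_n<2^{-n},\qquad\gamma/2<\int g_2<\gamma,\qquad\theta<a_n .
\end{equation}

\paragraph{Copies of the old tower.}
For $0\le i<N$ and $k\in\Z$, with $j=j(i)$, put
\[
w_{ik}=w\Big(\frac{k+j/R}r\Big),\qquad t_{ik}=t_*+i\tilde h+s_i+\omega(k+j/R)-hj/R .
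\]
Let $\cK$ be the set of pairs with $w_{ik}\ne0$. For $(i,k)\in\cK$ and $x=u/q'\in B'$, the orbit of $x$ avoids $(0,\theta)$ between the times $l_i$ and $i\tilde q+kq$. Summing (\ref{exact}) along (\ref{orbit}) gives
\[
S_{i\tilde q+kq}f_{n+1}(x)=t_*+i\tilde h+s_i+\omega(k+v_i)-hv_i .
\]
On $[0,r]$ the derivative of $\omega$ lies between $h$ and $h+4L$, and $|v_i-j/R|\le2/R$. So this Birkhoff sum is within $8L/R<\delta$ of $t_{ik}$.

For large $r$ the pair $(\beta,\phi)=(\alpha',f_{n+1})$ therefore has the following properties.
\begin{enumerate}
\item[(T1)] The intervals $B+l\beta$, $0\le l<q$, are disjoint in $\T$ and avoid $0$, and $S^\beta_q\phi>h-1$ on $B$.
\item[(T2)] For $(i,k)\in\cK$, the interval $B'+(i\tilde q+kq)\beta$ lies in the interior of $B+i\tilde p+kp$, and $|S^\beta_{i\tilde q+kq}\phi-t_{ik}|<\delta$ on $B'$.
\item[(T3)] $|S^\beta_l\phi(x)-S^\beta_l\phi(y)|<\delta$ whenever $l\le q$, $x,y\in B$ and $|x-y|\le1/q'$.
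\end{enumerate}
The times $i\tilde q+kq$, $(i,k)\in\cK$, differ from each other by at least $q$, and their distance from $0$ and from $q'$ tends to infinity. Also $S_{q'}f_{n+1}\le h'+4L'$ on $B'$. So, by (T1) and (T2), the intervals $(t_{ik},t_{ik}+H)$ are separated by gaps of length at least $1/2$, and lie in $(n,H'-n)$ for large $r$.

\paragraph{Passage to the limit.}
Properties (T1)--(T3) involve $\phi$ only on a compact subset of $\T\setminus\{0\}$. They persist if $\beta$ changes slightly and $\phi$ changes slightly in the uniform norm near that set. In each later step, taking $r$ large makes the change of rotation number and the correction $g_1$ as small as we wish, and confines $g_2$ to as small a neighbourhood of $0$ as we wish.

We can therefore choose the successive values of $r$ so that $\alpha_n$ converges to an irrational number $\alpha$, $f_n$ converges in $L^1$ to a function $f$, and $(\alpha,f)$ satisfies (T1)--(T3) for every $n$. By (\ref{small}), with the later corrections $g_1$ small enough, $g=f-f_0$ has Properties 1 and 2 of Proposition \ref{roof}.

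\subsection{Verification of the criterion.}
From now on $\alpha$ and $f$ are the limits; the other symbols keep their meaning from Section \ref{stepsec}. The space $L^2(X_m)$ is the orthogonal sum of the invariant subspaces
\[
\cH_\kappa=\{F\,|\ F(x+1,y)=e(\kappa)F(x,y)\},\qquad\kappa=0,\tfrac1m,\dots,\tfrac{m-1}m .
\]
Fix $\kappa$, and compute norms over one sheet of the cover. For $\psi\in L^2(0,H_n)$ let $J_n\psi$ be the element of $\cH_\kappa$ which equals $|B_n|^{-1/2}\psi(t)$ at $\varphi_t(x,0)$, for $x\in B_n$ and $0<t<H_n$, and vanishes outside the $m$ translates of this set. By (T1), $J_n$ is a tower. Put
\[
\nu_n=\sum_{(i,k)\in\cK}c_{ik}\,\delta_{t_{ik}},\qquad c_{ik}=\frac{w_{ik}}{\sqrt{Nr}}\,e\big(\kappa(i\tilde p+kp)\big).
\]
Then $\sum|c_{ik}|^2\le1$. We check the conditions of Lemma \ref{criterion} with $\eta_n=O(\sqrt{\delta_n})$. Implied constants are now absolute.

By (T1) for $n+1$ and by (T2), the intervals $B'+(i\tilde q+kq)\alpha$, $(i,k)\in\cK$, project to disjoint subintervals of $B$. We call them \emph{columns}. There are $(1-O(\delta))Nr$ columns with $w_{ik}=1$. Since $q'=(N+1)rq$ and $N\ge1/\delta$,
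\begin{equation}\label{columns}
Nr|B'|=(1+O(\delta))|B| .
\end{equation}

\paragraph{Condition (i).}
It suffices to treat continuous $F$ with compact support in $\{x\notin\Z,\ 0<y<f(x)\}$. Consider the levels $\varphi_{t_{ik}+t}(B'\times\{0\})$ of the $(n+1)$-st tower, with $(i,k)\in\cK$ and $0<t<H$. By (T2) and (T3), the oscillation of $F$ on these levels tends to zero uniformly as $n\to\infty$. By (\ref{columns}) their total area is at least $(1-O(\delta_n))H_n/q_n$. By (\ref{area}) it thus tends to $\int f$, the area of one sheet. This proves (i).

\paragraph{Condition (ii).}
Multiply $J_n\psi$ by $w_{ik}\big(|B|/(Nr|B'|)\big)^{1/2}$ above the column $(i,k)$, and by zero above the rest of $B$. By (\ref{columns}) this changes it by $O(\sqrt\delta)\|\psi\|$. The new function is supported in the $(n+1)$-st tower. By (T2), its value at $\varphi_t(x,0)$, $x\in B'$, is
\[
|B'|^{-1/2}\sum_{\cK}c_{ik}\,\psi\big(t-S^\alpha_{i\tilde q+kq}f(x)\big).
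\]
Replacing each Birkhoff sum by $t_{ik}$ gives $J_{n+1}(\nu_n*\psi)$. The changes have disjoint supports in $t$, so their total norm is at most $\delta\|\mathrm d\psi/\mathrm dt\|$. This proves (ii).

\paragraph{Condition (iii).}
Put $V_j=e(-\lambda hj/R)\,V(\lambda,j/R,\kappa p)$ and $z=\lambda\tilde h+\kappa\tilde p$. Then
\[
|\hat\nu_n(\lambda)|=\Big|\frac1{\sqrt N}\sum_{i=0}^{N-1}V_{j(i)}\,e(\lambda s_i+iz)\Big| .
\]
For $\lambda\in[1/A,A]$, (\ref{modulus}) gives $|V_j|\le2$. Together with (\ref{flat}) it shows that, if $z\in E_j$,
\begin{equation}\label{pointwise}
\big||\hat\nu_n(\lambda)|-1\big|\le\cE(z)+\delta+\big|1-w(\{j/R+\vartheta(\lambda)\})\big| .
\end{equation}

Let $W\subset[1/A,A]$ be an interval of length $1/\tilde h$. As $\lambda$ runs over $W$, $z$ goes once around $\T$ at constant speed. By (S2), $\tilde h\ge rq\int f_n\ge rh/2$. So $\vartheta$ varies on $W$ by at most
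\[
\frac{rA}{\varepsilon\tilde h}\le\frac{2A}{L}\le\delta .
\]
The last term of (\ref{pointwise}) therefore vanishes on $W$ for all but $O(\delta R)$ indices $j$. Since $|E_j|\le2/R$, we get $\int_W(|\hat\nu_n|-1)^2=O(\delta)|W|$.

Cover $[1/n,n]$ by disjoint intervals $W$ of this kind. If $\psi$ is supported in $(0,H)$, then
\[
\sum_W|W|\sup_W|\hat\psi|^2\le\|\hat\psi\|^2+\frac2{\tilde h}\,\|\hat\psi\|\,\Big\|\frac{\mathrm d\hat\psi}{\mathrm d\lambda}\Big\|\le\Big(1+\frac{4\pi H}{\tilde h}\Big)\|\psi\|^2 .
\]
As $H\le\tilde h$, this proves (iii).

\paragraph{Conclusion.}
By Lemma \ref{criterion}, each $\cH_\kappa$ has simple spectrum, of Lebesgue type on $(0,\infty)$. Complex conjugation maps $\cH_\kappa$ to $\cH_{-\kappa}$ and reflects spectral measures, so the type is also Lebesgue on $(-\infty,0)$. By ergodicity, only the constants contribute an atom at $0$. Summing over the $m$ values of $\kappa$ proves Proposition \ref{roof}.\qed

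\section{Smooth realization.}\label{smoothsec}
\subsection{The torus.}
Let $\alpha$ and $g$ be given by Proposition \ref{roof}. Form a torus from $\T\times[-\frac12,\frac12]$ by gluing $(x,\frac12)$ to $(x+\alpha,-\frac12)$. Take $b\in C_c^\infty(-1,1)$ with $b\ge0$ and $\int b=1$, and put
\[
\rho(x,y)=\rho_0(x,y)+\frac{g(x)}x\,b\Big(\frac yx\Big),
\]
the second term being zero unless $0<x<\frac15$. The function $\rho$ is smooth and positive away from the origin, and $\int\rho(x,y)\ud y=f(x)$. So the vector field $Y=\rho^{-1}\partial_y$ preserves the area $\rho\ud x\ud y$, and its flow is isomorphic to the suspension flow on $X_1$. Near the origin it is Hamiltonian, with Hamiltonian $x$ up to sign.

\begin{lemma}\label{chart}
There is a diffeomorphism from a punctured neighbourhood of the origin to a punctured disc which sends $\rho\ud x\ud y$ to the standard area. In the Cartesian coordinates of the disc, $Y$ and each of its derivatives are $O(|z|^{1/2})$, where $z=(x,y)$ is the original point.
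\end{lemma}

\begin{proof}
Write $z=\exp(-t)(\cos\phi,\sin\phi)$, with $t$ large. The area is $\mu\ud t\ud\phi$, where $\mu=|z|^2\rho\ge t^{-2}$. By Property 1 of Proposition \ref{roof}, $\mu$ and each of its derivatives are bounded. Define new polar coordinates by
\begin{equation}\label{polar}
\pi R^2=\int_t^\infty\!\!\int_0^{2\pi}\mu,\qquad\Phi=2\pi\,\frac{\int_0^\phi\mu(t,\cdot)}{\int_0^{2\pi}\mu(t,\cdot)} .
\end{equation}
Then $R\,|\partial_tR|\,\partial_\phi\Phi=\mu$, so the area becomes $R\ud R\ud\Phi$.

We have $R^2\ge2/t$. Hence every derivative of $(R,\Phi)$, and the reciprocal of the Jacobian, are bounded by powers of $t$. The same follows for the derivatives of the inverse map. Passing to Cartesian coordinates costs only powers of $1/R$. So every derivative of the Hamiltonian $\exp(-t)\cos\phi$ is $O(t^C\exp(-t))$, with $C$ depending on its order.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torus}]
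Take $m=1$, and use Lemma \ref{chart} as a chart at the origin. We get a smooth torus with a smooth area form. The field $Y$ extends to a $C^\infty$ area preserving vector field whose only zero is the origin. By Moser's theorem \cite{Mo}, a diffeomorphism carries this area form to a multiple of the standard one. The spectrum is given by Proposition \ref{roof}.
\end{proof}

\subsection{Other surfaces.}
\begin{proof}[Proof of Theorem \ref{surfaces}]
For general $m$, the same construction and the cover $x\in\R/m\Z$ give a smooth area preserving flow on a torus, with $m$ fixed points, isomorphic to the flow on $X_m$.

The surface $M$ is the connected sum of a torus and a closed surface $M_0$. Give $M_0$ a smooth area density, and choose a finite graph $\Gamma\subset M_0$, of zero area, whose complement is an open disc. A collar of the end of this disc is a half-cylinder of finite area. Formula (\ref{polar}) provides an area preserving diffeomorphism $\Psi$ from a punctured disc $\{0<R<R_0\}$ onto this collar, with $R\to0$ at $\Gamma$.

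Remove one fixed point from the torus, and glue in a neighbourhood of $\Gamma$ by means of Lemma \ref{chart} and $\Psi$. The result is diffeomorphic to $M$ and has a smooth positive density. By Moser's theorem we may identify this density with a multiple of the given one. Extend $Y$ by zero on $\Gamma$. It remains to choose the numbers $a_n$ in Proposition \ref{roof} so that this extension is smooth.

Over the compact annulus $\gamma_n\le R\le R_0/2$, pushing forward by $\Psi$ multiplies the size of the $n$-jet of a vector field by at most some $\Xi_n\geq1$. This number depends only on $\Psi$, $n$ and $\gamma_n$. So we can choose in advance a decreasing sequence with $a_{n-1}\le(n\Xi_n)^{-2}$.

By Property 2 of Proposition \ref{roof}, the disc $|z|\le2a_n$ has $\rho$-area at least $\gamma_n/3$. So, for large $n$, the region $2a_n\le|z|\le2a_{n-1}$ lies in the annulus above. There, by Lemma \ref{chart}, the derivatives of $\Psi_*Y$ of any fixed order $k\le n$ are $O_k(\Xi_na_{n-1}^{1/2})=O_k(1/n)$. Thus $Y$ and all its derivatives tend to zero at $\Gamma$, and the extension is $C^\infty$.

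The extended flow preserves area. Since $\Gamma$ has zero area, it is isomorphic to the flow on $X_m$, which has Lebesgue spectrum of multiplicity $m$.
\end{proof}

\begin{thebibliography}{FKU}
\bibitem[AK]{AK} D.~V. Anosov and A.~B. Katok. New examples in smooth ergodic theory. Ergodic diffeomorphisms. \emph{Trans. Moscow Math. Soc.} 23, 1970.

\bibitem[Ar]{Ar} V.~I. Arnold. Topological and ergodic properties of closed 1-forms with incommensurable periods. \emph{Funct. Anal. Appl.} 25, 1991.

\bibitem[Bo]{Bo} J. Bourgain. On the spectral type of Ornstein's class one transformations. \emph{Israel J. Math.} 84, 1993.

\bibitem[Di]{Di} J.~F. Dillon. \emph{Elementary Hadamard difference sets}. PhD thesis, University of Maryland, 1974.

\bibitem[Fa]{Fa} B. Fayad. Rank one and mixing differentiable flows. \emph{Invent. Math.} 160, 2005.

\bibitem[FFK]{FFK} B. Fayad, G. Forni and A. Kanigowski. Lebesgue spectrum of countable multiplicity for conservative flows on the torus. \emph{J. Amer. Math. Soc.} 34, 2021.

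\bibitem[FKU]{FKU} K. Fr{\c a}czek, A. Kanigowski and C. Ulcigrai. Singularity of the spectrum of typical minimal smooth area-preserving flows in any genus. arXiv:2505.13193.

\bibitem[Kah]{Kahn} J. Kahn. A linear programming perspective on the Frankl--R\"odl--Pippenger theorem. \emph{Random Structures Algorithms} 8, 1996.

\bibitem[Ka1]{Ka1} A.~B. Katok. Spectral properties of dynamical systems with an integral invariant on the torus. \emph{Funct. Anal. Appl.} 1, 1967.

\bibitem[Ka2]{Ka2} A.~B. Katok. Bernoulli diffeomorphisms on surfaces. \emph{Ann. of Math.} 110, 1979.

\bibitem[Ko]{Ko} A.~V. Kochergin. Mixing in special flows over a shifting of segments and in smooth flows on surfaces. \emph{Mat. Sb.} 96, 1975.

\bibitem[Ma]{Ma} N.~G. Markley. The Poincar\'e--Bendixson theorem for the Klein bottle. \emph{Trans. Amer. Math. Soc.} 135, 1969.

\bibitem[Mo]{Mo} J. Moser. On the volume elements on a manifold. \emph{Trans. Amer. Math. Soc.} 120, 1965.

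\bibitem[OA1]{OA1} OpenAI. A smooth three-torus diffeomorphism with simple Lebesgue spectrum. Preprint, github.com/openai/math, September 2026.

\bibitem[OA2]{OA2} OpenAI. Preprints on flat real Littlewood polynomials, 2026 (cited from memory).

\bibitem[Pr]{Pr} A.~A. Prikhod'ko. Littlewood polynomials and applications of them in the spectral theory of dynamical systems. \emph{Sb. Math.} 204, 2013.

\bibitem[Ra]{Ra} D. Ravotti. Quantitative mixing for locally Hamiltonian flows with saddle loops on compact surfaces. \emph{Ann. Henri Poincar\'e} 18, 2017.

\bibitem[SK]{SK} Ya.~G. Sinai and K.~M. Khanin. Mixing for some classes of special flows over rotations of the circle. \emph{Funct. Anal. Appl.} 26, 1992.

\bibitem[Ul]{Ul} C. Ulcigrai. Mixing of asymmetric logarithmic suspension flows over interval exchange transformations. \emph{Ergodic Theory Dynam. Systems} 27, 2007.
\end{thebibliography}

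\end{document}
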